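\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\title[The best constant in the noncommutative Khintchine inequality]
{The best constant in the noncommutative Khintchine inequality for all real exponents $p\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The noncommutative Khintchine inequality of Lust-Piquard bounds the $p$-th trace moment of a Rademacher or Gaussian matrix series in terms of its square function. The best constant was found by Haagerup for scalars, and by Buchholz for matrices when $p$ is an even integer. We determine it for every real $p\ge4$: it is the Gaussian moment $\E|g|^p$, as for scalars. After the series is shifted by multiples of its variance and of the identity, a Hessian formula for $\Tr Y_+^3$ reduces the problem to a differential inequality in one real variable. A Wronskian argument then settles $p>6$, and the maximum principle together with a weighted fourth moment estimate settles $4<p<6$. For $2<p\le3$ the scalar constant is no longer valid, and we show that the best constant is $2$. Finally, equality holds for a Gaussian series with $p\ge4$ exactly when its coefficients commute. This gives a refinement of McCarthy's trace inequality, for $q\ge2$ and any number of summands, which is exact for all commuting matrices.
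\end{abstract}

\maketitle

\section{Introduction}

For positive semidefinite matrices $P_1,\dots,P_N$, McCarthy \cite{McCarthy1967} proved that
\begin{equation}\label{eq:mccarthy}
    \Tr(P_1+\dots+P_N)^q\ge \Tr P_1^q+\dots+\Tr P_N^q,\qquad q\ge 1.
\end{equation}
When $N=2$ and $q\ge2$, a mixed term can be added on the right. This was shown by Audenaert \cite{Audenaert2012} for $2\le q\le3$, and by Li and Zhou \cite{LiZhou2026} and Zhang \cite{Zhang2026} for $q>3$. For $q>2$, the resulting bound is in general strict even for scalars. A lower bound that involves all the mixed terms, for every $N$, is provided by the noncommutative Khintchine inequality. To make it exact for commuting matrices, one has to prove that inequality with its scalar constant.

The inequality is the following. Let $A_1,\dots,A_N$ be Hermitian matrices, and put
\[
    S=A_1^2+\dots+A_N^2 .
\]
Let $\xi_1,\dots,\xi_N$ be independent, and either all Rademacher or all standard real Gaussian. For $p\ge2$, Lust-Piquard \cite{LustPiquard1986} (see also \cite{LustPiquardPisier1991}) proved that
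\begin{equation}\label{eq:khintchine}
    \E\Tr\Big|\sum_{i=1}^N\xi_iA_i\Big|^p\le K_p\Tr S^{p/2},
\end{equation}
with a constant that depends neither on $N$ nor on the order of the matrices. From now on, $K_p$ is the least such constant. For scalars, Haagerup \cite{Haagerup1981} showed that the best constant is
\[
    \gamma_p=\E|g|^p=\frac{2^{p/2}}{\sqrt\pi}\,\Gamma\Big(\frac{p+1}2\Big),
\]
where $g$ is a standard Gaussian variable. Buchholz \cite{Buchholz2001,Buchholz2005} proved that $K_p=\gamma_p$ when $p$ is an even integer. His argument expands the moment over pair partitions and is confined to these exponents. For other exponents there are non-sharp bounds, such as $K_p\le(p-1)^{p/2}$ for $p\ge3$ \cite{MJCFT2014}; for the constants at $p=1$, see \cite{HaagerupMusat2007}. Hein\"avaara's theorem \cite{Heinavaara2025} transfers sharp inequalities from scalars to the real span of two matrices for all $p$, but it has no analogue for three matrices. To our knowledge, $K_p$ has not been determined for any $p>2$ that is not an even integer.

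We prove the following theorem.

\begin{theorem}\label{thm:main}
For Rademacher and for Gaussian coefficients, the best constant in \eqref{eq:khintchine} is as follows.
\begin{enumerate}[label=\textup{(\roman*)}]
    \item If $p\ge4$, then $K_p=\gamma_p$.
    \item If $2<p\le3$, then $K_p=2$, which is larger than $\gamma_p$.
\end{enumerate}
\end{theorem}

Part \textup{(i)} is the main result and occupies Sections \ref{sec:ode}--\ref{sec:middle}. Part \textup{(ii)} is more elementary and is proved in Section \ref{sec:small}. For $3<p<4$ we obtain only $\max\{2,\gamma_p\}\le K_p\le p-1$. The equality case, the version for rectangular matrices, and the refinement of \eqref{eq:mccarthy} are given in Section \ref{sec:sharpness}.

For part \textup{(i)}, it is enough to treat the Gaussian series $X=\sum_ig_iA_i$. We study the function
\[
    Z(a,b)=\E\Tr(X-aS-bI)_+^3 .
\]
The Hessian identity for $\Tr|Y|^3$ in \cite[Section~5]{LiZhou2026} is used there to obtain a lower bound. It also gives an upper bound, and this leads to an inequality that involves $Z$ alone:
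\[
    Z_{ab}+aZ_a+bZ_b-3Z\ge0 .
\]
Averaging over the hyperbolas $ab=t$ produces an ordinary differential inequality, which is an equation in the scalar case. Its solution at $t=0$ is a multiple of $\E\Tr|X|^p$. We recover $\Tr S^{p/2}$ from the half-line $t<0$ when $p>6$, and from the half-line $t>0$ when $4<p<6$.

Several ingredients are classical. Gaussian integration by parts followed by a Hessian bound is a standard route to \eqref{eq:khintchine}; see \cite{Tropp2018,vanHandel2017}. Shifts of $X$ by multiples of $S$ occur inside the exponential in \cite{Oliveira2010,Tropp2012}. The functions $(x-b)_+^3$ are familiar from scalar comparison theorems \cite{Eaton1970,Pinelis1994}. What is new is the closed differential inequality and its use to find the exact constant.

All matrices in a given formula have the same order $n$, unless we say otherwise, and $\Tr I=n$. We write $Y_+$ for the positive part of a Hermitian matrix $Y$, $\norm{Y}$ for the operator norm, and $\norm{Y}_p=(\Tr|Y|^p)^{1/p}$. The letters $g,g_i$ and $\varepsilon,\varepsilon_i$ denote independent standard Gaussian and Rademacher variables, respectively.

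\section{Preliminaries}\label{sec:prelim}

Let $Y$ be Hermitian, with eigenvalues $\eta_j$ and orthonormal eigenvectors $u_j$. For a Hermitian matrix $H$, define
\begin{equation}\label{eq:energy}
    \cE(Y,H)=\sum_{\eta_j>0>\eta_k}\frac{\eta_j|\eta_k|}{\eta_j+|\eta_k|}\,
    |\langle u_j,Hu_k\rangle|^2\ge0 .
\end{equation}
Identity \eqref{eq:hessian} below is the one-sided form of \cite[(5.2)]{LiZhou2026}.

\begin{lemma}\label{lem:hessian}
The function $F(Y)=\Tr Y_+^3$ is of class $C^2$ on the Hermitian matrices, and
\begin{equation}\label{eq:hessian}
    D^2F(Y)[H,H]=6\Tr Y_+H^2-6\,\cE(Y,H).
\end{equation}
In addition, $DF(Y)[H]=3\Tr Y_+^2H$, $D^2F(Y)[H,I]=6\Tr Y_+H$, and
\begin{equation}\label{eq:hessian-size}
    |D^2F(Y)[H,K]|\le6\norm{Y_+}\norm{H}_2\norm{K}_2 .
\end{equation}
\end{lemma}

\begin{proof}
If $f\in C^2(\R)$, then $Y\mapsto\Tr f(Y)$ is of class $C^2$, its first derivative is $\Tr f'(Y)H$, and in an eigenbasis of $Y$ its second derivative is
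\[
    \sum_{j,k}f'^{[1]}(\eta_j,\eta_k)H_{jk}K_{kj}.
\]
Here $f'^{[1]}(x,y)=\int_0^1f''(ux+(1-u)y)\,du$ is the divided difference of $f'$. This standard formula follows from the polynomial case by approximation; see \cite[proof of Lemma~5.1]{LiZhou2026}. For $f(x)=x_+^3$,
\[
    f'^{[1]}(x,y)=3(x_++y_+)\quad(xy\ge0),\qquad
    f'^{[1]}(x,y)=3x-\frac{3x|y|}{x+|y|}\quad(x>0>y).
\]
Since $\sum_{j,k}3\bigl((\eta_j)_++(\eta_k)_+\bigr)|H_{jk}|^2=6\Tr Y_+H^2$, this gives \eqref{eq:hessian}. The choice $K=I$ gives the formula for $D^2F(Y)[H,I]$. All the numbers $f'^{[1]}(\eta_j,\eta_k)$ lie in $[0,6\norm{Y_+}]$, so \eqref{eq:hessian-size} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:wick}
Let $B_1,\dots,B_N$ be Hermitian and $T=\sum_iB_i^2$. Then
\[
    \E\Big(\sum_ig_iB_i\Big)^4\le T^2+2\sum_iB_iTB_i .
\]
\end{lemma}

\begin{proof}
By Wick's formula, the left side is $T^2+\sum_iB_iTB_i+\sum_{i,j}B_iB_jB_iB_j$. Moreover,
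\[
    \sum_iB_iTB_i-\sum_{i,j}B_iB_jB_iB_j
    =\frac12\sum_{i,j}[B_i,B_j][B_i,B_j]^*\ge0 .\qedhere
\]
\end{proof}

The next lemma reduces the Rademacher case to the Gaussian case. It is the only place where we use Hein\"avaara's theorem.

\begin{lemma}\label{lem:signs}
If $p\ge3$, then
\[
    \E\Tr\Big|\sum_i\varepsilon_iA_i\Big|^p\le\E\Tr\Big|\sum_ig_iA_i\Big|^p .
\]
\end{lemma}

\begin{proof}
We replace the signs one at a time, conditioning on the other coefficients. It is therefore enough to show that $\E\Tr|B+\varepsilon A|^p\le\E\Tr|B+gA|^p$ for Hermitian $A,B$. By \cite[Theorem~1.3]{Heinavaara2025}, there is a positive measure $\mu$ on $\R^2$ such that
\[
    \Tr|B+xA|^p=p(p+1)\int_{\R^2}|b+xa|^p\,d\mu(a,b),\qquad x\in\R .
\]
So we may assume that $A=a$ and $B=b$ are real numbers, and we argue as in \cite{Eaton1970}. Put $\phi(x)=|b+xa|^p+|b-xa|^p$. The function $\phi''$ is even and convex, hence nondecreasing on $[0,\infty)$. As $\phi'(0)=0$, the quotient $\phi'(x)/x$ is nondecreasing for $x>0$. Thus $u\mapsto\phi(\sqrt u)$ is convex, and Jensen's inequality gives $\E\phi(g)\ge\phi(1)$.
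\end{proof}

\section{A differential inequality for shifted cubic traces}\label{sec:ode}

Let $X=\sum_ig_iA_i$. The kernel of $S$ is the common kernel of the $A_i$. After restricting to its orthogonal complement, we may assume that $S>0$, and we do so in Sections \ref{sec:ode}--\ref{sec:middle}. The \emph{scalar model} is the case $n=N=1$, $A_1=1$, in which $X=g$ and $S=1$. For real $a,b$, set
\[
    Y=X-aS-bI,\qquad Z(a,b)=\E\Tr Y_+^3 .
\]

\begin{theorem}\label{thm:pde}
The function $Z$ is of class $C^2$ on $\R^2$, and
\begin{equation}\label{eq:pde}
    \Delta(a,b):=Z_{ab}+aZ_a+bZ_b-3Z=6\sum_i\E\,\cE(Y,A_i)\ge0 .
\end{equation}
In the scalar model, $\Delta=0$.
\end{theorem}

\begin{proof}
All moments of $\norm X$ are finite. By Lemma \ref{lem:hessian}, we may therefore differentiate twice under the expectation, and
\begin{equation}\label{eq:derivatives}
    Z_a=-3\,\E\Tr SY_+^2,\qquad
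    Z_b=-3\,\E\Tr Y_+^2,\qquad
    Z_{ab}=6\,\E\Tr SY_+ .
\end{equation}
Since $Y+aS+bI=X$, it follows that
\[
    3Z-aZ_a-bZ_b=3\,\E\Tr XY_+^2=\sum_i\E\bigl(g_i\,DF(Y)[A_i]\bigr).
\]
Gaussian integration by parts and \eqref{eq:hessian} turn the last sum into
\[
    \sum_i\E\,D^2F(Y)[A_i,A_i]=6\,\E\Tr SY_+-6\sum_i\E\,\cE(Y,A_i).
\]
The first term on the right is $Z_{ab}$, which proves \eqref{eq:pde}. For $n=1$, the sum in \eqref{eq:energy} is empty.
\end{proof}

Now fix $p>4$. Let $J=\R$ if $p>6$, and $J=(0,\infty)$ if $4<p\le6$. For $t\in J\cup\{0\}$, define
\begin{equation}\label{eq:y}
    y(t)=\int_0^\infty Z(t/b,b)\,b^{p-4}\,db ,
\end{equation}
and let $y_0$ be the same function in the scalar model. We use the operator
\[
    \cL v=tv''+(2t+4-p)v'-pv .
\]

\begin{theorem}\label{thm:ode}
The function $y$ is finite and continuous on $J\cup\{0\}$, is of class $C^2$ on $J$, and tends to $0$ as $t\to+\infty$. For $t\in J$,
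\begin{equation}\label{eq:ode}
    \cL y(t)=\int_0^\infty\Delta(t/b,b)\,b^{p-4}\,db\ge0 .
\end{equation}
The function $y_0$ is positive, satisfies $\cL y_0=0$ on $J$, and
\begin{equation}\label{eq:theta}
    \theta:=\frac{y(0)}{y_0(0)}=\frac{\E\Tr|X|^p}{\gamma_p}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with convergence. By Lemma \ref{lem:hessian}, a partial derivative of $Z$ of order $k\in\{0,1,2\}$ is bounded in modulus by $C\,\E\norm{Y_+}^{3-k}$, where $C$ does not depend on $a,b$. If $s_0>0$ is the least eigenvalue of $S$, then
\[
    \norm{Y_+}\le\bigl(\norm X+|a|\norm S-b\bigr)_+\quad(a\in\R),\qquad
    \norm{Y_+}\le\bigl(\norm X-as_0-b\bigr)_+\quad(a\ge0).
\]
Evaluate such a derivative at $(t/b,b)$, with $t$ in a compact set. As $b\to\infty$, it decays faster than every power of $1/b$. As $b\to0$, it is $O(b^{k-3})$, and it decays faster than every power of $b$ if the compact set lies in $(0,\infty)$. Hence $y\in C^2(J)$, and
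\[
    y'(t)=\int_0^\infty Z_a(t/b,b)\,b^{p-5}\,db,\qquad
    y''(t)=\int_0^\infty Z_{aa}(t/b,b)\,b^{p-6}\,db .
\]
Indeed, in the case $p>6$ these integrands and the one in \eqref{eq:y} are $O(b^{p-7})$ near $0$. For $t\ge0$, we have $0\le Z(t/b,b)\le Z(0,b)$ by \eqref{eq:derivatives}. Dominated convergence gives the continuity of $y$ on $[0,\infty)$ and the limit at $+\infty$.

With $Z$, its derivatives, and $\Delta$ all evaluated at $(t/b,b)$, the chain rule gives
\[
    b^{p-4}\Delta
    =\frac{d}{db}\bigl(b^{p-4}Z_a+b^{p-3}Z\bigr)
    +t\,b^{p-6}Z_{aa}+(2t+4-p)\,b^{p-5}Z_a-p\,b^{p-4}Z .
\]
For $t\in J$, the preceding estimates show that $b^{p-4}Z_a+b^{p-3}Z$ tends to $0$ at both ends of $(0,\infty)$. Integration over $b$ proves \eqref{eq:ode}.

In the scalar model, $Z>0$ and $\Delta=0$, so $y_0>0$ and $\cL y_0=0$. Finally, $X$ and $-X$ have the same law, and therefore
\[
    y(0)=\frac12\,\E\Tr|X|^p\int_0^1(1-u)^3u^{p-4}\,du .
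\]
Dividing by the same formula for the scalar model gives \eqref{eq:theta}.
\end{proof}

By \eqref{eq:theta}, the inequality to be proved is $\theta\le\Tr S^{p/2}$.

\section{The exponent range $p>6$}\label{sec:large}

In this range the function $y$ is defined on the whole line, and $\Tr S^{p/2}$ governs its growth at $-\infty$.

\begin{theorem}\label{thm:large}
Let $p>6$. Then $y/y_0$ is nonincreasing on $(-\infty,0]$ and tends to $\Tr S^{p/2}$ at $-\infty$. In particular,
\[
    \E\Tr|X|^p\le\gamma_p\Tr S^{p/2}.
\]
\end{theorem}

\begin{proof}
For $\tau\ge1$, the substitution $b=\tau u$ gives
\begin{align*}
    y(-\tau^2)&=\tau^p\int_0^\infty\E\Tr\bigl(\tau^{-1}X+u^{-1}S-uI\bigr)_+^3\,u^{p-4}\,du,\\
    y'(-\tau^2)&=-3\tau^{p-2}\int_0^\infty\E\Tr S\bigl(\tau^{-1}X+u^{-1}S-uI\bigr)_+^2\,u^{p-5}\,du .
\end{align*}
The positive part in these formulas has norm at most $(\norm X+\norm S/u-u)_+$. Since $p>6$, both integrands have integrable majorants independent of $\tau$. Thus $y$ and $y'$ grow at most polynomially at $-\infty$, and
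\[
    \lim_{\tau\to\infty}\tau^{-p}y(-\tau^2)
    =\int_0^\infty\Tr\bigl(u^{-1}S-uI\bigr)_+^3\,u^{p-4}\,du
    =\Tr S^{p/2}\int_0^1\Big(\frac1u-u\Big)^3u^{p-4}\,du .
\]
The same statements hold for $y_0$, with $S=1$. Hence $y/y_0\to\Tr S^{p/2}$ at $-\infty$.

For $t<0$, consider the weighted Wronskian
\[
    W(t)=|t|^{4-p}e^{2t}\bigl(y'y_0-yy_0'\bigr).
\]
By Theorem \ref{thm:ode},
\[
    W'(t)=\frac{|t|^{4-p}e^{2t}}{t}\bigl(y_0\,\cL y-y\,\cL y_0\bigr)\le0 .
\]
The polynomial growth gives $W(t)\to0$ as $t\to-\infty$. Therefore $W\le0$, which means that $(y/y_0)'\le0$ on $(-\infty,0)$. It follows that $\theta\le\Tr S^{p/2}$.
\end{proof}

\section{The exponent range $4<p<6$}\label{sec:middle}

Here the integral \eqref{eq:y} diverges for $t<0$, so we work with $t>0$. Put
\[
    \nu=\frac p2-2\in(0,1),\qquad r(\mu)=\frac{\mu}{1+\mu}.
\]
For $\lambda>0$, let
\[
    R_\lambda=\lambda(\lambda I+S)^{-1},\qquad
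    X_\lambda=R_\lambda^{1/2}XR_\lambda^{1/2},
\]
and define
\[
    Q=\int_0^\infty\E\bigl(\Tr X^4-\Tr X_\lambda^4\bigr)\lambda^{\nu-1}\,d\lambda,
    \qquad
    \kappa=\int_0^\infty\bigl(1-r(\mu)^4\bigr)\mu^{\nu-1}\,d\mu>0 .
\]
Both integrals converge, because $0\le R_\lambda\le I$ and $I-R_\lambda=O(1/\lambda)$ at infinity. In the scalar model, $Q=3\kappa$.

We first identify $Q$ as an integral of $y$. The argument is an instance of the Birman--Schwinger principle.

\begin{lemma}\label{lem:counting}
With $c_\nu=\frac38\int_0^1u^\nu(1-u)^2\,du$, we have
\begin{equation}\label{eq:counting}
    \int_0^\infty\bigl(y(0)-y(t)\bigr)t^{-\nu-1}\,dt=c_\nu Q .
\end{equation}
\end{lemma}

\begin{proof}
All integrands below are nonnegative, so the order of integration may be changed freely. Since $p-4=2\nu$, the substitution $t=ab$ shows that the left side of \eqref{eq:counting} equals
\begin{equation}\label{eq:double}
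    \int_0^\infty\!\!\int_0^\infty\bigl(Z(0,b)-Z(a,b)\bigr)a^{-\nu-1}b^\nu\,da\,db .
\end{equation}
Let $m(a,\beta)$ be the number of eigenvalues of $X-aS$ that exceed $\beta$. It is nonincreasing in $a$, and
\[
    \Tr(X-aS-bI)_+^3=3\int_b^\infty(\beta-b)^2m(a,\beta)\,d\beta .
\]
Insert this in \eqref{eq:double} and integrate over $0<b<\beta$. The result is
\[
    8c_\nu\,\E\int_0^\infty\!\!\int_0^\infty\bigl(m(0,\beta)-m(a,\beta)\bigr)a^{-\nu-1}\beta^{\nu+3}\,da\,d\beta .
\]
After the substitution $a=\beta/\lambda$, this becomes
\[
    8c_\nu\,\E\int_0^\infty\!\!\int_0^\infty\bigl(m(0,\beta)-m(\beta/\lambda,\beta)\bigr)\beta^3\lambda^{\nu-1}\,d\beta\,d\lambda .
\]
Now
\[
    X-\frac\beta\lambda S-\beta I=R_\lambda^{-1/2}(X_\lambda-\beta I)R_\lambda^{-1/2}.
\]
By Sylvester's law of inertia, $m(\beta/\lambda,\beta)$ is the number of eigenvalues of $X_\lambda$ that exceed $\beta$. The integral over $\beta$ is therefore
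\[
    \frac14\bigl(\Tr X_+^4-\Tr(X_\lambda)_+^4\bigr)\lambda^{\nu-1}.
\]
By the symmetry of $X$, its expectation is $\frac18\E(\Tr X^4-\Tr X_\lambda^4)\lambda^{\nu-1}$. This proves \eqref{eq:counting}.
\end{proof}

The quantity $Q$ involves only fourth moments of $X$, and it can be estimated sharply.

\begin{lemma}\label{lem:fourth}
We have $Q\le3\kappa\Tr S^{p/2}$.
\end{lemma}

\begin{proof}
Omitting the dependence on $\lambda$, write
\[
    R=R_\lambda,\qquad V=I-R,\qquad B_i=R^{1/2}A_iR^{1/2},\qquad T=\sum_iB_i^2 .
\]
Then $X_\lambda=\sum_ig_iB_i$. A prime will denote the derivative in $\lambda$. From $\lambda R'=RV$ we get $\lambda B_i'=\frac12(VB_i+B_iV)$, and hence
\[
    \lambda\bigl(\Tr X_\lambda^4\bigr)'=4\Tr VX_\lambda^4,\qquad
    \lambda\bigl(\Tr T^2\bigr)'=2\Tr VT^2+2\sum_i\Tr VB_iTB_i .
\]
Since $V\ge0$, Lemma \ref{lem:wick} gives
\[
    \lambda\bigl(\E\Tr X_\lambda^4\bigr)'
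    \le4\Tr VT^2+8\sum_i\Tr VB_iTB_i
    =4\lambda\bigl(\Tr T^2\bigr)'-4\Tr VT^2 .
\]
Each of the functions $\phi(\lambda)=\E\Tr X_\lambda^4$ and $\phi(\lambda)=\Tr T^2$ is rational and bounded on $(0,\infty)$. Integration by parts therefore gives
\[
    \int_0^\infty\lambda^\nu\phi'(\lambda)\,d\lambda
    =\nu\int_0^\infty\bigl(\phi(\infty)-\phi(\lambda)\bigr)\lambda^{\nu-1}\,d\lambda .
\]
Multiply the preceding inequality by $\lambda^{\nu-1}$ and integrate. With $M=\nu I+V\ge0$, we obtain
\begin{equation}\label{eq:Q-bound}
    \nu Q\le4\int_0^\infty\bigl(\nu\Tr S^2-\Tr MT^2\bigr)\lambda^{\nu-1}\,d\lambda .
\end{equation}

We claim that $T$ can be replaced in \eqref{eq:Q-bound} by $T_0=R^2S$. The matrices $M$ and $T_0$ commute, and $\Tr M(T-T_0)^2\ge0$. Thus
\[
    \Tr MT^2\ge\Tr MT_0^2+2\Tr MT_0(T-T_0),
\]
and the claim will follow from
\begin{equation}\label{eq:linear}
    \int_0^\infty\Tr MT_0(T-T_0)\,\lambda^{\nu-1}\,d\lambda\ge0 .
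\end{equation}
Choose a basis in which $S$ is diagonal, with entries $s_j>0$. Put
\[
    w_{jk}=\sum_i|(A_i)_{jk}|^2,\qquad r_j=r(\lambda/s_j).
\]
Then $w_{jk}=w_{kj}\ge0$ and $\sum_kw_{jk}=s_j$. The diagonal entries of $R$ are the $r_j$, so that
\[
    (T-T_0)_{jj}=r_j\sum_kw_{jk}(r_k-r_j).
\]
The left side of \eqref{eq:linear} is therefore $\sum_{j,k}w_{jk}\Lambda_{jk}$, where
\[
    \Lambda_{jk}=\int_0^\infty(\nu+1-r_j)\,r_j^3\,s_j\,(r_k-r_j)\,\lambda^{\nu-1}\,d\lambda .
\]
Substitute $\lambda=s_j\mu$. Then $r_j=r(\mu)$ and $r_k-r_j=r(\mu)(s_j-s_k)/(s_j\mu+s_k)$. This gives
\[
    \Lambda_{jk}=(s_j-s_k)\int_0^\infty\frac{s_j^\nu}{\mu+s_k/s_j}\,\omega(\mu)\,d\mu,
    \qquad
    \omega(\mu)=\bigl(\nu+1-r(\mu)\bigr)r(\mu)^4\mu^{\nu-1}>0 ,
\]
and the integral converges since $\nu<1$. Consequently,
\[
    \Lambda_{jk}+\Lambda_{kj}
    =(s_j-s_k)\int_0^\infty\Big(\frac{s_j^\nu}{\mu+s_k/s_j}-\frac{s_k^\nu}{\mu+s_j/s_k}\Big)\omega(\mu)\,d\mu .
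\]
The expression in large parentheses has the sign of $s_j-s_k$. Hence $\Lambda_{jk}+\Lambda_{kj}\ge0$, and \eqref{eq:linear} follows from the symmetry of $w_{jk}$.

With $T_0$ in place of $T$, the bound \eqref{eq:Q-bound} reads
\[
    \nu Q\le4\sum_js_j^{2+\nu}\int_0^\infty
    \Bigl(\nu\bigl(1-r(\mu)^4\bigr)-\bigl(1-r(\mu)\bigr)r(\mu)^4\Bigr)\mu^{\nu-1}\,d\mu .
\]
Since $\mu(r^4)'=4(1-r)r^4$, one more integration by parts shows that the integral equals $\nu\kappa-\nu\kappa/4$. As $2+\nu=p/2$, the lemma is proved.
\end{proof}

\begin{theorem}\label{thm:middle}
Let $4<p<6$. Then
\[
    \E\Tr|X|^p\le\gamma_p\Tr S^{p/2}.
\]
\end{theorem}

\begin{proof}
Put $v=y-\theta y_0$. By Theorem \ref{thm:ode}, $v$ is continuous on $[0,\infty)$, vanishes at $0$ and at $+\infty$, and satisfies $\cL v\ge0$ on $(0,\infty)$. At a point $t>0$ where $v$ has a positive maximum, we would have $v'=0$ and $v''\le0$, and hence $\cL v\le-pv<0$. So $v\le0$, that is,
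\begin{equation}\label{eq:comparison}
    \theta\bigl(y_0(0)-y_0(t)\bigr)\le y(0)-y(t),\qquad t\ge0 .
\end{equation}
Integrate against $t^{-\nu-1}\,dt$, and apply Lemma \ref{lem:counting} to both $y$ and $y_0$. Together with Lemma \ref{lem:fourth}, this yields
\begin{equation}\label{eq:chain}
    3\kappa\,\theta\le Q\le3\kappa\Tr S^{p/2}.
\end{equation}
The assertion now follows from \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)}]
Theorems \ref{thm:large} and \ref{thm:middle} give $K_p\le\gamma_p$ for Gaussian coefficients when $p>4$ and $p\ne6$. For fixed matrices, both sides of the inequality are continuous in $p$, so the cases $p=4$ and $p=6$ follow. Lemma \ref{lem:signs} gives the same bound for Rademacher coefficients.

For the reverse bound, take $n=1$ and $A_i=N^{-1/2}$. In the Gaussian case there is equality with the constant $\gamma_p$. In the Rademacher case, the left side of \eqref{eq:khintchine} tends to $\gamma_p$ as $N\to\infty$, by the central limit theorem and the boundedness of the higher moments.
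\end{proof}

\section{The exponent range $2<p<4$}\label{sec:small}

The upper bound in this section adapts the exchangeable pair argument of \cite{MJCFT2014}. We finish that argument with operator concavity instead of H\"older's inequality.

\begin{proposition}\label{prop:small}
Let $2<p<4$. For Rademacher and for Gaussian coefficients,
\[
    \max\{2,\gamma_p\}\le K_p\le\max\{2,p-1\}.
\]
\end{proposition}

\begin{proof}
Put $\alpha=p-2$, $c=\max\{2,p-1\}$, and $\psi(x)=x|x|^\alpha$. For real $x\ne x'$,
\begin{equation}\label{eq:scalar}
    \frac{\psi(x)-\psi(x')}{x-x'}\le\frac c2\bigl(|x|^\alpha+|x'|^\alpha\bigr).
\end{equation}
For $\alpha\ge1$, this holds because $\psi'(x)=(p-1)|x|^\alpha$ is convex. Let $\alpha<1$, so that $c=2$. If $xx'\le0$, the left side is a convex combination of $|x|^\alpha$ and $|x'|^\alpha$. Otherwise we may assume that $x>x'>0$, and then \eqref{eq:scalar} is equivalent to $x'x^\alpha\le x\,x'^\alpha$, which is true.

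Let $U=\sum_i\varepsilon_iA_i$ and $U_i=U-2\varepsilon_iA_i$. Reversing the sign $\varepsilon_i$ interchanges $U$ and $U_i$. Hence
\[
    \E\Tr|U|^p=\sum_i\E\bigl(\varepsilon_i\Tr A_i\psi(U)\bigr)
    =\frac14\sum_i\E\Tr(U-U_i)\bigl(\psi(U)-\psi(U_i)\bigr).
\]
Fix $i$, and let $(x_j,u_j)$ and $(x_k',u_k')$ be the spectral pairs of $U$ and $U_i$. We have $\langle u_j,(U-U_i)u_k'\rangle=(x_j-x_k')\langle u_j,u_k'\rangle$. By \eqref{eq:scalar}, the last trace satisfies
\begin{align*}
    \sum_{j,k}(x_j-x_k')\bigl(\psi(x_j)-\psi(x_k')\bigr)|\langle u_j,u_k'\rangle|^2
    &\le\frac c2\sum_{j,k}\bigl(|x_j|^\alpha+|x_k'|^\alpha\bigr)|\langle u_j,(U-U_i)u_k'\rangle|^2\\
    &=2c\Tr A_i^2\bigl(|U|^\alpha+|U_i|^\alpha\bigr).
\end{align*}
Thus $\E\Tr|U|^p\le c\,\E\Tr S|U|^\alpha$. The function $x^{\alpha/2}$ is operator concave and $\E U^2=S$, so $\E|U|^\alpha\le S^{\alpha/2}$. This proves $K_p\le c$ for Rademacher coefficients. For Gaussian coefficients, replace each $A_i$ by $\ell$ copies of $A_i/\sqrt\ell$, which leaves $S$ unchanged, and let $\ell\to\infty$.

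The bound $K_p\ge\gamma_p$ comes from scalars, as before. To see that $K_p\ge2$, let $e_0,\dots,e_N$ be orthonormal and take $A_i=e_0e_i^*+e_ie_0^*$. The nonzero eigenvalues of $\sum_i\xi_iA_i$ are $\pm(\sum_i\xi_i^2)^{1/2}$, while $S$ has the eigenvalues $N,1,\dots,1$. By Jensen's inequality,
\[
    K_p\ge\frac{2\,\E(\sum_i\xi_i^2)^{p/2}}{N^{p/2}+N}\ge\frac{2N^{p/2}}{N^{p/2}+N},
\]
and the right side tends to $2$ as $N\to\infty$.
\end{proof}

For $2<p\le3$, we have $\gamma_p\le\gamma_3=2\sqrt{2/\pi}<2$, and the two bounds in Proposition \ref{prop:small} coincide. This proves Theorem \ref{thm:main}\textup{(ii)}.

\section{Equality and sharpness}\label{sec:sharpness}

The identity \eqref{eq:pde} also determines the extremal Gaussian series.

\begin{proposition}\label{prop:equality}
Let $p\ge4$ and $X=\sum_ig_iA_i$. Then $\E\Tr|X|^p=\gamma_p\Tr S^{p/2}$ if and only if the matrices $A_i$ commute with each other.
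\end{proposition}

\begin{proof}
Commuting $A_i$ can be diagonalized simultaneously. The $j$-th diagonal entry of $X$ is then Gaussian with variance $S_{jj}$, and equality follows.

Assume now that equality holds. We may suppose that $S>0$. We first show that
\begin{equation}\label{eq:vanishing}
    \Delta(0,b)=0\qquad\text{for every }b>0 .
\end{equation}
If $p>6$, the monotone function $y/y_0$ of Theorem \ref{thm:large} is constant on $(-\infty,0]$. If $4<p<6$, both inequalities in \eqref{eq:chain} are equalities, so \eqref{eq:comparison} is an equality on $[0,\infty)$. In either case, $y=\theta y_0$ and $\cL y=0$ on an open half-line with endpoint $0$. The function $\Delta$ is continuous and nonnegative, so \eqref{eq:ode} gives $\Delta(t/b,b)=0$ for $t$ in that half-line. Letting $t\to0$ proves \eqref{eq:vanishing}.

For $p\in\{4,6\}$, we use $\Delta(0,b)=6\,\E\Tr S(X-bI)_+-3\,\E\Tr X(X-bI)_+^2$. It gives
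\[
    \int_0^\infty\Delta(0,b)\,b^{p-4}\,db
    =\frac{3\bigl((p-1)\,\E\Tr SX^{p-2}-\E\Tr X^p\bigr)}{(p-1)(p-2)(p-3)} .
\]
Here $\E\Tr SX^2=\Tr S^2$. Also, Lemma \ref{lem:wick} and the inequality $\Tr SA_iSA_i\le\Tr S^2A_i^2$ give $\E\Tr SX^4\le3\Tr S^3$. Since $\gamma_4=3$ and $\gamma_6=15$, the integral is at most $0$, and \eqref{eq:vanishing} holds again.

By Lemma \ref{lem:hessian}, $\cE$ is continuous. Thus \eqref{eq:pde} and \eqref{eq:vanishing} imply that $\cE(H-bI,A_i)=0$ for every $i$, every $b>0$, and every $H$ in the real span of $A_1,\dots,A_N$. If $b$ is not an eigenvalue of $H$, this says that $A_i$ commutes with the spectral projection of $H$ for $(b,\infty)$. Integrating over $b>0$, we see that $A_i$ commutes with $H_+$. The same holds for $(-H)_+$, so $A_i$ commutes with $H$.
\end{proof}

Theorem \ref{thm:main} passes to non-Hermitian coefficients without loss.

\begin{corollary}\label{cor:rectangular}
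Let $C_1,\dots,C_N$ be complex rectangular matrices of a common size, and let $p\ge4$. For Rademacher and for Gaussian coefficients,
\begin{align*}
    \E\Big\|\sum_i\xi_iC_i\Big\|_p^p
    &\le\frac{\gamma_p}2\Big(\Tr\Big(\sum_iC_iC_i^*\Big)^{p/2}+\Tr\Big(\sum_iC_i^*C_i\Big)^{p/2}\Big)\\
    &\le\gamma_p\Big(\sum_i\norm{C_i}_p^2\Big)^{p/2}.
\end{align*}
The constant $\gamma_p$ cannot be decreased in either bound.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to $A_i=\bigl(\begin{smallmatrix}0&C_i\\C_i^*&0\end{smallmatrix}\bigr)$. Then $\Tr|\sum_i\xi_iA_i|^p=2\|\sum_i\xi_iC_i\|_p^p$, and $S$ is the direct sum of $\sum_iC_iC_i^*$ and $\sum_iC_i^*C_i$. The second inequality is the triangle inequality for $\norm{\cdot}_{p/2}$. Real scalars show that the constant is optimal.
\end{proof}

By finite-rank approximation, the corollary holds for operators in the Schatten $p$-class. In particular, for $p\ge4$ this class has the same type $2$ constant as $L_p$, when the average is taken in the $p$-th mean.

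We return to McCarthy's inequality \eqref{eq:mccarthy}.

\begin{corollary}\label{cor:mccarthy}
Let $P_1,\dots,P_N$ be positive semidefinite and $q\ge2$. Then
\[
    \Tr\Big(\sum_iP_i\Big)^q
    \ge\frac1{\gamma_{2q}}\,\E\Tr\Big|\sum_ig_iP_i^{1/2}\Big|^{2q}
    \ge\sum_i\Tr P_i^q .
\]
The first inequality is an equality if and only if the $P_i$ commute with each other.
\end{corollary}

\begin{proof}
The first inequality and its equality case are Theorem \ref{thm:main}\textup{(i)} and Proposition \ref{prop:equality}, with $p=2q$ and $A_i=P_i^{1/2}$. For the second, we use the Clarkson--McCarthy inequality \cite{McCarthy1967}
\[
    \norm{B+C}_p^p+\norm{B-C}_p^p\ge2\norm B_p^p+2\norm C_p^p,\qquad p\ge2 .
\]
Applying it to one symmetric variable $g_i$ at a time gives $\E\|\sum_ig_iA_i\|_p^p\ge\gamma_p\sum_i\norm{A_i}_p^p$.
\end{proof}

\section{Conclusion}

For every real $p\ge4$, the noncommutative Khintchine inequality holds with its scalar constant $\gamma_p$, and the extremal Gaussian series are the commuting ones. Both statements come from the differential inequality \eqref{eq:ode}, used on $t<0$ for $p>6$ and on $t>0$ for $4<p<6$. For $2<p\le3$, the best constant is $2$, and it is approached by the noncommuting matrices in the proof of Proposition \ref{prop:small}.

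The interval $3<p<4$ remains open. The two lower bounds $2$ and $\gamma_p$ cross there, at $p=3.38\ldots$, so the scalar constant fails on part of that interval. We do not know whether $K_p=\max\{2,\gamma_p\}$ throughout it.

\begin{thebibliography}{99}

\bibitem{Audenaert2012}
K.~M.~R. Audenaert, \emph{Trace inequalities for completely monotone functions and Bernstein functions}, Linear Algebra Appl. \textbf{437} (2012), 601--611.

\bibitem{Buchholz2001}
A.~Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. \textbf{319} (2001), 1--16.

\bibitem{Buchholz2005}
A.~Buchholz, \emph{Optimal constants in Khintchine type inequalities for fermions, Rademachers and $q$-Gaussian operators}, Bull. Pol. Acad. Sci. Math. \textbf{53} (2005), 315--321.

\bibitem{Eaton1970}
M.~L. Eaton, \emph{A note on symmetric Bernoulli random variables}, Ann. Math. Statist. \textbf{41} (1970), 1223--1226.

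\bibitem{Haagerup1981}
U.~Haagerup, \emph{The best constants in the Khintchine inequality}, Studia Math. \textbf{70} (1981), 231--283.

\bibitem{HaagerupMusat2007}
U.~Haagerup and M.~Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. \textbf{250} (2007), 588--624.

\bibitem{Heinavaara2025}
O.~Hein\"avaara, \emph{Tracial joint spectral measures}, Invent. Math. \textbf{239} (2025); arXiv:2310.03227.

\bibitem{LiZhou2026}
X.~Li and B.~Zhou, \emph{A negative exponent range for Audenaert's complementary McCarthy trace inequality}, arXiv preprint, 2026.

\bibitem{LustPiquard1986}
F.~Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 289--292.

\bibitem{LustPiquardPisier1991}
F.~Lust-Piquard and G.~Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. \textbf{29} (1991), 241--260.

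\bibitem{MJCFT2014}
L.~Mackey, M.~I. Jordan, R.~Y. Chen, B.~Farrell, and J.~A. Tropp, \emph{Matrix concentration inequalities via the method of exchangeable pairs}, Ann. Probab. \textbf{42} (2014), 906--945.

\bibitem{McCarthy1967}
C.~A. McCarthy, \emph{$c_p$}, Israel J. Math. \textbf{5} (1967), 249--271.

\bibitem{Oliveira2010}
R.~I. Oliveira, \emph{Sums of random Hermitian matrices and an inequality by Rudelson}, Electron. Commun. Probab. \textbf{15} (2010), 203--212.

\bibitem{Pinelis1994}
I.~Pinelis, \emph{Extremal probabilistic problems and Hotelling's $T^2$ test under a symmetry condition}, Ann. Statist. \textbf{22} (1994), 357--368.

\bibitem{Tropp2012}
J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Tropp2018}
J.~A. Tropp, \emph{Second-order matrix concentration inequalities}, Appl. Comput. Harmon. Anal. \textbf{44} (2018), 700--736.

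\bibitem{vanHandel2017}
R.~van Handel, \emph{Structured random matrices}, in: Convexity and Concentration, IMA Vol. Math. Appl. \textbf{161}, Springer, New York, 2017, 107--156.

\bibitem{Zhang2026}
T.~Zhang, \emph{Clarkson--McCarthy type inequalities, part II: refinements, unitary orbits, unitarily invariant norms and $\ell_s$--$\ell_s$ estimates}, arXiv:2611.00459, 2026.

\end{thebibliography}

\end{document}
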